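\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Minimal diffeomorphisms of open manifolds]{Beyond compactness: Minimal diffeomorphisms of open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the interior of every compact connected smooth manifold with nonempty boundary, of dimension at least $4$, admits a $C^\infty$ diffeomorphism all of whose orbits are dense. Some finiteness assumption is needed: for every $n\geq 3$ there is a connected open subset of $\R^n$ that admits no minimal homeomorphism.
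\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
The subject of this paper is an existence problem that goes back to the Scottish Book. A homeomorphism $f$ is \emph{minimal} if every full orbit $\{f^j(x):j\in\Z\}$ is dense. A manifold is \emph{open} if it is connected, non-compact and has no boundary. An open manifold is \emph{tame} if it is the interior of a compact smooth manifold. Ulam \cite[Problem 115]{Scottish} asked for a homeomorphism of $\R^n$ under which every point but one has a dense orbit. His problem is the first case of the following one, whose compact counterpart is a classical theme of topological dynamics \cite{Gottschalk58}.

\begin{question}\label{q:1}
Which open manifolds admit a minimal homeomorphism?
\end{question}

We settle Question~\ref{q:1} for tame manifolds of dimension at least four. There is no obstruction at all.

\begin{theorem}\label{thm:main}
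Every tame open manifold of dimension $n\geq 4$ admits a minimal $C^\infty$ diffeomorphism.
\end{theorem}

Consequently, in these dimensions the behaviour that Ulam asked for occurs on every closed manifold, whatever its fundamental group and Euler characteristic.

\begin{corollary}\label{cor:closed}
Let $P$ be a nonempty finite subset of a closed connected smooth manifold of dimension at least $4$. There is a homeomorphism of this manifold, smooth outside $P$, that fixes each point of $P$ and has all other orbits dense.
\end{corollary}

Theorem~\ref{thm:main} suggests a second question.

\begin{question}\label{q:2}
Does every open manifold of sufficiently high dimension admit a minimal homeomorphism?
\end{question}

\noindent{\bfseries Answer 2} {\itshape No, as the next theorem shows.}

\begin{theorem}\label{thm:wild}
Let $f$ be a homeomorphism of a connected manifold $M$, and suppose that some compact set meets every orbit. Then $H_1(M;\Z)$ has a finitely generated $\Z[f_*,f_*^{-1}]$-submodule with free abelian quotient. In particular, for every $n\geq3$ some connected open subset of $\R^n$ admits no minimal homeomorphism.
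\end{theorem}

Theorem~\ref{thm:main} is false for $n=2$. Our proof uses $n\geq 4$ in several places, and we do not decide whether the theorem holds for $n=3$.

\subsection{Minimality without compactness: historic overview}
Gottschalk \cite{Gottschalk44} showed that on a non-compact, locally compact space the forward orbits cannot all be dense. Question~\ref{q:1} therefore has to be about full orbits. The best known results on it are negative. The plane is excluded by Brouwer's translation theorem. Le Calvez and Yoccoz \cite{LCY} proved that no finitely punctured $2$-sphere has a minimal homeomorphism, which solved Ulam's problem for $n=2$. Hern\'andez-Corbato, Le Calvez and Ruiz del Portal \cite{HLR} excluded orientation-reversing minimal homeomorphisms of $\R^3$.

The standard source of positive examples is a flow on a closed manifold that is already minimal, or minimal away from its zeros. One stops it at finitely many points and deletes the zeros. This works for punctured tori and for punctured orientable surfaces of higher genus; see \cite{Beniere} for flows and \cite{Pries} for diffeomorphisms in genus one and two. We know of no published construction that applies to manifolds of arbitrary topology in any dimension above two.

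\subsection{Work leading to the solution}
Fathi and Herman \cite{FH} used the Anosov--Katok method to obtain minimal diffeomorphisms of closed manifolds with a locally free circle action. Their main step is a conjugation after which a given small open set meets every circle of the action. We borrow this goal from them. Their scheme itself does not apply here, because it needs a global circle action and produces dense forward orbits.

Our conjugations come from the Denjoy--Rees technique, introduced by Rees \cite{Rees} and developed by B\'eguin, Crovisier and Le Roux \cite{BCL}. A homeomorphism is copied along a long tower of disjoint iterates of a set. It may move points very far, yet conjugation by it changes the dynamics only at the ends of the tower. Boro\'nski, \v Cin\v c and Oprocha \cite{BCO} solved Barge's entropy problem by applying this technique to a homeomorphism of the pseudo-arc built for the purpose, with one fixed point and odometers everywhere else. We follow their plan of building a simple aperiodic model and then conjugating it along towers. In \cite{BCL,BCO} the uncontrolled orbits are collected in ``waste bins''. In this paper \emph{all} orbits are collected, and every open set takes its turn as the bin.

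\subsection{Description of the main ingredients of the proof}
The model is provided by the following result, whose precise version is Theorem~\ref{thm:model}.

\begin{theorem}\label{thm:modelShort}
Every tame open manifold of dimension at least $4$ has a diffeomorphism $f$ and a compact connected invariant set $Z$ such that:
\begin{enumerate}
\item $f|_Z$ is an irrational element of a free circle action on $Z$,
\item every orbit closure meets $Z$, and
\item a dense set of points can be joined to $Z$ by paths on which the iterates of $f$ are equicontinuous.
\end{enumerate}
\end{theorem}

Circles are used as traps, in the spirit of Wilson \cite{Wilson}. The difficulty is to keep (3), which can fail as soon as a hypersurface separates orbits with different futures. We begin with a gradient flow and replace its handles of index $0$ and $1$ by an attractor that is fibred by circles. All remaining stable manifolds then have codimension at least two. Orbits between saddles are caught by traps placed \emph{inside} the unstable manifolds, where they cut no orbit coming from a repeller. Traps and repellers are tied to the attractor by cylinders of periodic orbits. Finally the saddles are removed along arcs going to infinity.

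The tower conjugations are small only in the $C^0$ sense. We obtain a smooth limit by placing the ends of the towers outside larger and larger compact sets.

Sections~\ref{sec:prelim} and~\ref{sec:morse} contain notation and the Morse theory that we need. The model is built in Section~\ref{sec:model}. Section~\ref{sec:DR} adapts the Denjoy--Rees technique, and Sections~\ref{sec:main} and~\ref{sec:wild} prove Theorems~\ref{thm:main} and~\ref{thm:wild}. An elementary shrinking lemma is proved in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Smooth means $C^\infty$, and $\T=\R/\Z$. The \emph{standard action} of $\T$ on $\C\times\R^k$ rotates the first factor. We write $\Diff_c(U)$ for the diffeomorphisms with compact support in $U$. A \emph{cell} in an $n$-manifold is the image of a compact convex subset of $\R^n$, of any dimension, under a smooth chart defined near it.

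\begin{definition}\label{def:adm}
Let $f$ be the time-one map of a smooth flow $\varphi$ on a manifold with a metric. Let $Z$ be a compact invariant set in which all $\varphi$-orbits are periodic, with the same irrational least period. We call these orbits the \emph{circles} of $Z$. A cell $D$ is \emph{admissible} if:
\begin{enumerate}
\item the sets $f^j(D)$, $j\in\Z$, are pairwise disjoint,
\item the family $\{f^j|_D\}_{j\in\Z}$ is equicontinuous,
\item the $\alpha$- and $\omega$-limit sets of each point of $D$ meet $Z$, and
\item $D$ meets each circle at most once.
\end{enumerate}
\end{definition}

Since $f$ is minimal on each circle, a closed $f$-invariant set that meets $Z$ contains a circle.

A vector field $Y$ is \emph{descending} for a function $F$ if it vanishes at the critical points of $F$ and $YF<0$ elsewhere. The index of a hyperbolic zero is the dimension of its unstable manifold. A subset of an $n$-manifold is \emph{thin} if it lies in a countable union of smooth images of manifolds of dimension at most $n-2$. We use the following standard facts.

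\begin{enumerate}
\item[(T1)] A generic arc misses a given thin set. Hence removing a thin set from a connected manifold leaves a dense connected set. If $n\geq4$, a generic finite union of arcs away from the zeros of a flow meets no orbit twice, because the pairs $(x,\varphi^t(x))$ have codimension $n-1>2$. The perturbations can be taken flat at the endpoints of the arcs, which are then exempt from these conclusions. These are cases of the multijet transversality theorem \cite[II.4]{GG}.
\item[(T2)] Let $W$ be an immersed submanifold made of orbits of a descending field, issuing from a fixed piece of a level set. After a generic small perturbation of the field in an open set $O$, it is transverse to the stable manifolds along all orbits that cross $O$ (see \cite{Smale}). Transverse invariant manifolds whose dimensions add up to at most $n$ share no nonconstant orbit.
\item[(T3)] A descending field can be changed in a thin slab next to a regular level, so that it stays descending and its holonomy is composed with the end of any given compactly supported isotopy of that level \cite[Lemma 4.7]{Milnor}.
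\item[(T4)] In a connected manifold of dimension $m\geq2$, two finite families of disjoint embeddings of closed $m$-balls, with the same index set, are ambient isotopic. In the orientable case one must assume that corresponding embeddings induce the same orientation \cite[Section 8.3]{Hirsch}.
\end{enumerate}

\section{Morse functions revisited}\label{sec:morse}

In this section and the next, $N$ is a compact connected smooth manifold of dimension $n\geq4$ with $\partial N\neq\emptyset$, and $M=\Int N$. Indices of zeros on $\partial N$ are computed in the double of $N$.

\begin{lem}\label{lem:morse}
There are a smooth function $F$ on $N$, a descending field $Y$ tangent to $\partial N$, and finitely many disjoint compact domains $H_+$ and $H_s$, $s\in\Ss$, in $M$, each with a circle action preserving $F$ and $Y$, such that the following hold.
\begin{enumerate}
\item $H_+$ and a smaller domain $Z_+\subset\Int H_+$ are connected sublevel sets of $F$ with connected regular boundaries. The action on $Z_+$ is free. Every point of $H_+$ not fixed by the action flows into $\Int Z_+$.
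\item $H_s$ is a ball and its interior contains a domain $Z_s\cong\T\times D^{n-1}$ on which the action is free. Both are components of superlevel sets with regular boundary. Every point of $H_s$ not fixed by the action flows backward into $\Int Z_s$.
\item Each of $\Sigma_+=\partial H_+$ and $\Sigma_s=\partial H_s$ has infinitely many fixed points near which the action on it is the standard one on $\C\times\R^{n-3}$.
\item The zeros of $Y$ outside $Z_+\cup\bigcup_s Z_s$, called \emph{saddles}, are hyperbolic and finite in number. Their stable manifolds meet $M$ in thin sets. The only saddle in $H_+$ has index $2$.
\item A saddle $p\in M$ has index $k\in\{2,\dots,n-1\}$. It has a chart in $\R^k\times\R^{n-k}$ in which $F$ and $Y$ are $O(k)$-invariant and the local unstable manifold is $\R^k\times\{0\}$.
\item If the unstable manifold of a saddle $p\in\partial N$ meets $M$, then $p$ has index $1$ or $2$. In the first case it has no nonconstant orbit in $\partial N$. In the second it has two, and they end at saddles of index $1$.
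\end{enumerate}
\end{lem}

\begin{proof}
Take a Morse function $\phi$ on $\partial N$ with a Morse--Smale gradient. Take a function $\sigma$ on $\partial N$ that equals $-1$ near the critical points of index at most $1$ and $+1$ near the others. On a thin bicollar of $\partial N$ in the double put $F(z,r)=\phi(z)+\sigma(z)r^2$. Extend $F$ to a Morse function on the double. Let $Y$ be its negative gradient for a metric that is a product on the bicollar and Euclidean in Morse charts.

A critical point of $\phi$ of index $j\leq1$ has index $j+1$ for $F$, and its stable manifold lies in $\partial N$. One of index $j\geq2$ keeps its index, and its unstable manifold lies in $\partial N$. This gives (6).

By (T2) we may assume that the unstable arcs of the index $1$ points in $M$ end at minima in $M$. By rearrangement \cite[Theorem 4.1]{Milnor} we lower the critical points in $M$ of index $0$ and $1$ below all the others. They then lie in a sublevel set $H_0\subset M$ built from $0$- and $1$-handles. The points of $M$ that do not flow into $H_0$ form a thin set, so $H_0$ is connected.

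Choose an $(n-2)$-manifold $Q$ with a proper Morse function $u\geq0$ that has one minimum, of value $0$, and otherwise only finitely many critical points of index $1$, with values in $(1/8,1/4)$. On $Q\times\C$ put
$$F_+(q,w)=u(q)+(|w|^2-1)^2.$$
Along the linear homotopy from $F_+$ to $u+|w|^2$ the value $2$ stays regular. So $\{F_+\leq2\}$ is a connected $1$-handlebody. Such a handlebody is determined by its first Betti number and its orientability. As $\dim Q\geq2$, we can choose $Q$ so that $\{F_+\leq2\}\cong H_0$.

Replace $F$ on $H_0$ by $F_+$ plus a constant, matching collars. Let $\T$ rotate $w$ and set
$$Z_+=\{F_+\leq1/2\},\qquad H_+=\{F_+\leq 17/16\}.$$
The critical points of $F_+$ outside $Z_+$ lie in $\{w=0\}$. One has index $2$ and lies in $H_+$. The others have index $3\leq n-1$ and lie outside $H_+$. The domain $Z_+$ is the product of $\T$ and a connected $1$-handlebody of dimension $n-1\geq3$, so its boundary is connected. Hence so is $\Sigma_+$, which is obtained from it by surgery on a circle.

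Let $\Ss$ be the set of local maxima in $M$. On $\R^{n-2}\times\C$ put $F_-(q,w)=|q|^2+(|w|^2-1)^2$. Identify a small superlevel ball around each $s\in\Ss$ with the ball $\{F_-\leq2\}$, and replace $F$ there by a constant minus $F_-$. Set $Z_s=\{F_-\leq1/2\}$ and $H_s=\{F_-\leq3/2\}$. This creates one saddle, of index $n-2\geq2$.

Finally choose a new descending field. Take it equal to the old one near $\partial N$, to the negative gradient for a product metric near $H_+$ and the $H_s$, and to the standard linear field in Morse charts at the other saddles in $M$. Then (1)--(6) hold.
\end{proof}

Let $\Ps$ be the set of saddles in $M$ of index at least $3$. For $p\in\Ps$ of index $k$, write $\R^k=\C^m$ or $\R^k=\C^m\times\R$, and let $\T$ act on the chart in (5) by scalar multiplication on $\C^m$. Let $U_p$ be a small closed round disc in $\R^k\times\{0\}$, and let $S_p=\partial U_p$. The action on $S_p$ is free, except for two fixed \emph{poles} when $k$ is odd. Let $c_p\subset S_p$ be the circle in the first coordinate line of $\C^m$.

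Let $L$ be the union of the forward orbits of all poles and of all nonconstant orbits in $M$ that issue from saddles of index at most $2$.

\begin{lem}\label{lem:tubes}
One can modify $Y$ among descending fields, without changing it on $\partial N$ or near $H_+$, the saddles, the $Z_s$ and the $U_p$, so that the following hold.
\begin{enumerate}
\item For $s\in\Ss$, the flow carries an invariant solid torus $\T\times D^{n-2}\subset\partial Z_s$ equivariantly into $\partial Z_+$.
\item For $p\in\Ps$, the flow carries a tubular neighbourhood of $c_p$ in its level into $\partial Z_+$, equivariantly on $c_p$. The radius function $r_p$ of this neighbourhood, extended to be constant on orbits, is invariant both under the action near $p$ and under the action on $H_+$.
\item The tubes swept out in (1) and (2) are pairwise disjoint.
\item Every orbit in $L$ enters $Z_+$. The union of $L$, $Z_+$ and the saddles in $M$ is closed in $M$.
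\end{enumerate}
\end{lem}

\begin{proof}
Let $B$ be the closed unit ball of $\C\times\R^{n-3}$. Let $\Delta$ be the disc of radius $3/4$ in $\C\times\{0\}$ and $c\subset\Delta$ the circle of radius $1/2$.

For $s\in\Ss$ choose an equivariant embedding $e_s\colon B\to\Sigma_s$. We may take the charts at the saddles so small that they are pairwise disjoint and miss the backward orbits of a neighbourhood of each $e_s(c)$.

For $p\in\Ps$ the circle $c_p$ bounds a disc in $S_p$, because $k\geq3$. Thickening this disc gives an embedding $e_p$ of $B$ in the level of $S_p$, inside the chart, which maps $c$ equivariantly onto $c_p$. By uniqueness of tubular neighbourhoods we may assume that $e_p$ maps the small round tubes around $c$ onto invariant tubes around $c_p$. Let $r_p$ be the distance to $c$ in these coordinates.

We treat the indices $i\in\Ss\cup\Ps$ in increasing order of the level of $e_i(B)$. The basin of $H_+$ is open and dense in $M$. So some interior point of $e_i(B)$ flows to a point of $\Sigma_+$ outside the images of the $2$-discs $e_{i'}(\Delta)$ already treated. Using (T3) just below $e_i(B)$, contract $e_i(B)$ into a small neighbourhood of that point. This does not affect the descent of the earlier balls.

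At the end each $e_i$ flows to an embedding $\bar e_i\colon B\to\Sigma_+$, and the discs $\bar e_i(\Delta)$ are disjoint. Replace $B$ by an invariant ellipsoid so close to $\Delta$ that the sets $\bar e_i(B)$ are disjoint. Choose disjoint equivariant embeddings $e_i'\colon B\to\Sigma_+$. Their orientations can be prescribed, since the reflection in the last coordinate is equivariant. By (T4), and (T3) just above $\Sigma_+$, we can arrange that $\bar e_i=e_i'$ for all $i$. Together with Lemma~\ref{lem:morse}(1),(2), this gives (1)--(3).

The set $L$ is made of invariant manifolds of dimension at most $2$, and the stable manifolds have dimension at most $n-2$ in $M$. Apply (T2) in the part of $M$ outside small closed neighbourhoods of the tubes, $H_+$, the saddles, the $Z_s$ and the $U_p$. An orbit of $L$ that ends at a saddle has to cross this open set. So after the perturbation every orbit of $L$ enters $Z_+$.

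Outside $Z_+$, a limit of orbits of $L$ is a broken trajectory that starts at a pole or at a saddle of index at most $2$. By Lemma~\ref{lem:morse}(6) its first piece in $M$ belongs to $L$. That piece enters $Z_+$, so it is also the last one. This proves (4).
\end{proof}

\section{Proof of Theorem~\ref{thm:modelShort}}\label{sec:model}

Here is the version of Theorem~\ref{thm:modelShort} that we use later.

\begin{theorem}\label{thm:model}
On $M$ there are a compatible metric, a smooth flow with time-one map $f$, and a set $Z$ as in Definition~\ref{def:adm}, with the following properties.
\begin{itemize}
\item[$\mathbf{A_1}$.] $Z$ is connected. Finitely many admissible cells contained in $Z$ together meet every circle.
\item[$\mathbf{A_2}$.] The closure of every $f$-orbit meets $Z$.
\item[$\mathbf{A_3}$.] For every nonempty open set $V$ there are admissible cells $D_1,\dots,D_l$, $l\geq0$, such that consecutive terms of $V,D_1,\dots,D_l,Z$ intersect.
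\end{itemize}
\end{theorem}

\begin{proof}
Let $Y$ be given by Lemma~\ref{lem:tubes}. For $i\in\Ss\cup\Ps$ let $T_i$ be the compact tube swept out between its initial solid torus and $\partial Z_+$, and let $C_i\cong\T\times[0,1]$ be its core. We may make the tubes thinner whenever we wish.

\smallskip\noindent\emph{Arcs to infinity.}
Join each saddle $p\in M$ to $\partial N$ by a smooth embedded arc that is transverse to $\partial N$ and meets it only at its end. We require the arcs to be disjoint and, apart from their initial points, to miss the saddles, $Z_+$, $L$ and all the sets $Z_s$, $U_q$, $C_i$.

This is possible for the following reasons. The domains $Z_+$ and $Z_s$ have connected boundaries, and the $U_q$ are disjoint closed discs of positive codimension, so together they do not separate $N$. An arc can leave $p$ in a stable direction. The remaining sets are thin, as $n\geq4$. Let $A$ be the union of the arcs.

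\smallskip\noindent\emph{The set $Z$.}
For $p\in\Ps$ of even index put $Z_p=S_p$. For odd index let $Z_p$ be $S_p$ minus two invariant open caps around the poles. Take the caps so small that the forward orbits of their closures enter $Z_+$ and, before that, miss $A$, the cores $C_i$, and the discs $U_q$ with $q\neq p$.

Let $L'$ be the union of these orbits, $L$, the discs $U_p$ and the saddles in $M$. Then $L'\cup Z_+$ is closed in $M$. Shrink the tubes so that they miss $A$ and $L'$, except that $T_p$ meets $S_p$ near $c_p$.

By Lemma~\ref{lem:tubes}(1), the circle actions near $Z_+$ and the $Z_s$ extend along the tubes $T_s$, level by level. We obtain a free action $R$ on a neighbourhood of
$$Z^*=Z_+\cup\bigcup_{s\in\Ss}(Z_s\cup T_s).$$
It preserves $F$ and the oriented orbits of $Y$. Choose coordinates $(\vartheta,x,t)\in\T\times D^{n-2}\times[-1,1]$ on $T_s$ in which $R$ translates $\vartheta$ and $Y$ is a positive multiple of $\partial_t$. Let $\lambda\colon D^{n-2}\to[0,1]$ be smooth, equal to $1$ near the boundary, and zero only at $0$. Enlarge the repellers and the attractor to
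$$\hat Z_s=Z_s\cup\{t\leq-\lambda(x)\},\qquad \hat Z_+=Z_+\cup\bigcup_{s\in\Ss}\{t\geq\lambda(x)\},$$
where the sets in braces are taken in $T_s$. These are smooth invariant domains with boundaries transverse to $Y$. The domains $\hat Z_s$ and $\hat Z_+$ touch along the single circle $\gamma_s=\{x=0,\ t=0\}$. Put
$$Z=\hat Z_+\cup\bigcup_{s\in\Ss}\hat Z_s\cup\bigcup_{p\in\Ps}(Z_p\cup C_p).$$
This set is compact and connected.

\smallskip\noindent\emph{The vector field.}
Extend the action near $p\in\Ps$ along $T_p$, level by level, to an action $R_p$ near $Z_p\cup C_p$. Near the lower end of $C_p$ both $R$ and $R_p$ are defined. By Lemma~\ref{lem:tubes}(2), both preserve $r_p$ and they agree on $C_p$.

Glue the generators of $R$ and of the $R_p$ by a partition of unity near $Z\cup Z^*$, and cut the result off. This gives a field $\rho$ with $\rho F=0$, which we take equal to the generator of $R$ near $Z^*$. Near $Z_p$ it is a multiple of the generator of $R_p$, and near $C_p$ it preserves $r_p$.

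Fix a slightly larger sublevel set $Z_+^\circ\supset Z_+$ that contains no saddle and misses $A$. We take the support of $\rho$ so small that it misses $A$ and meets $L'\setminus Z_+^\circ$ only near the sets $Z_p$, where $L'$ is $R_p$-invariant.

Choose a smooth function $a\geq0$ on $N$ that vanishes exactly on $Z$, such that $aY$ is $R$-invariant near $Z^*$. This is possible by averaging, since $Z$ and the direction of $Y$ are invariant there. Fix an irrational number $\theta>0$ and put
$$X=aY+\theta\rho.$$
Write $X^t$ for its flow. Every orbit in $Z$ has least period $1/\theta$. The zeros of $X$ are the saddles, and $XF<0$ outside $Z$ and the saddles.

\begin{claim}\label{cl:limits}
Let $y\in M\setminus Z$ not be a saddle. Its forward $X$-orbit does one of the following:
\begin{enumerate}
\item[(i)] it converges to a saddle;
\item[(ii)] it tends to some $Z_p$, and eventually lies in the local unstable manifold of $p$;
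\item[(iii)] it tends to a circle in $\partial\hat Z_+$.
\end{enumerate}
The points of type (iii) form an open set, and $\{X^t\}_{t\geq0}$ is equicontinuous at each of them. The same statements hold for backward orbits, with some $\hat Z_s$ in place of $\hat Z_+$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:limits}]
Near $Z^*$ the flow of $X$ is the composition of $R_{\theta t}$ with the flow of $aY$. A point $z\in\partial\hat Z_+$ has arbitrarily small neighbourhoods $J$ that are flow boxes for $Y$ with exit face in $\hat Z_+$. Since $a$ vanishes on that face,
\begin{equation}\label{eq:box}
X^t(J)\subset R_{\theta t}(J)\qquad\text{for all }t\geq0.
\end{equation}
Points of $\partial\hat Z_s$ have such boxes for $t\leq0$.

Since $F$ is a Lyapunov function, $\omega(y)$ is either a saddle or a connected subset of $Z$ in one level of $F$. If it contains a point $z\in\partial\hat Z_+$, the orbit enters every box around $z$. Then \eqref{eq:box} gives (iii), openness and equicontinuity. It cannot contain a point $z\in\partial\hat Z_s$, since the backward boxes would put $y$ arbitrarily close to the circle of $z$.

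In the remaining case $\omega(y)\subset Z_p\cup C_p$ for some $p$. If its level is below that of $Z_p$, then $r_p$ is eventually constant along the orbit, hence zero. This contradicts $y\notin Z$. So $\omega(y)\subset Z_p$. Near $Z_p$, the projection of the orbit along $Y$ to the level of $Z_p$ stays in one $R_p$-orbit. That orbit must lie in $Z_p$, which gives (ii).

The proof for backward orbits is the same.
\end{proof}

\begin{claim}\label{cl:noconn}
A nonconstant $X$-orbit in $M$ that issues from a saddle stays in $L'\cup Z_+^\circ$ and tends to $Z$ in forward time.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cl:noconn}]
Near the saddle $X$ is a positive multiple of $Y$, so the orbit begins in $L'$. If the index is at most $2$, it follows an orbit of $L$ until it enters $Z_+^\circ$. Otherwise it begins in some $U_p$, where its radial direction changes only by the action $R_p$. It then either tends to $Z_p$, or passes through a cap and follows the orbits of that cap into $Z_+^\circ$. The set $Z_+^\circ$ is forward invariant and contains no saddle, so Claim~\ref{cl:limits} finishes the proof.
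\end{proof}

\noindent\emph{Removing the saddles.}
Let $E\subset M$ be the set of points whose forward $X$-orbit converges to a saddle. It is thin, by Lemma~\ref{lem:morse}(4). By (T1) we can perturb the arcs of $A$, keeping their endpoints, so that their interiors miss $E$ and no $X$-orbit meets $A$ twice. We keep their interiors disjoint from the closed set $Z\cup Z^*\cup L'\cup Z_+^\circ$. By the two claims, every nonconstant orbit that meets $A$ in $M$ tends to $Z$ in \emph{both} time directions.

Let $\eta\colon N\to[0,1]$ be smooth, zero exactly on $A$, and equal to $1$ near $Z\cup Z^*$. The field $\eta X$ defines a complete flow $\varphi$ on $M'=M\setminus A$. Each arc of $A$ is attached to $\partial N$ at one end, so $M'$ is diffeomorphic to $M$. We prove the theorem on $M'$, with $f=\varphi^1$ and the metric inherited from $N$.

\smallskip\noindent\emph{Property $\mathbf{A_1}$.}
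The set $Z$ is a finite union of compact submanifolds, possibly with boundary, on which $\varphi$ is a free circle action. Cover their orbit spaces by finitely many small balls and half-balls and take local sections. These sections are admissible cells, because $\theta$ is irrational.

\smallskip\noindent\emph{Property $\mathbf{A_2}$.}
A $\varphi$-orbit is either a whole nonconstant $X$-orbit, or one of the two halves of an $X$-orbit cut by $A$. In both cases it tends to $Z$ in at least one direction.

\smallskip\noindent\emph{Property $\mathbf{A_3}$.}
Let $\Omega_s$ be the open set of points of $M\setminus Z$ whose backward $X$-orbit tends to $\hat Z_s$. It is the union of the forward images of a narrow exterior collar of $\partial\hat Z_s\setminus\gamma_s$. That hypersurface is $\T\times S^{n-2}$ minus a circle, so $\Omega_s$ is connected. By Claim~\ref{cl:limits} and Lemma~\ref{lem:morse}(5),(6), the points of $M\setminus Z$ outside all $\Omega_s$ lie in countably many submanifolds of positive codimension. Hence $Z\cup\bigcup_s\Omega_s$ is dense.

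Let $\Omega_s'$ be obtained from $\Omega_s$ by removing $E$ and all orbits that meet $A$. We have removed a thin set, so $\Omega_s'$ is connected and dense in $\Omega_s$.

Let $y\in\Omega_s'$. Its forward orbit is not of type (ii), because such an orbit lies in $U_p$ and issues from $p$. So it is of type (iii) in both directions. Small boxes \eqref{eq:box} also work for $\varphi$, since $\eta=1$ near $Z$. It follows that $\Omega_s'$ is open and that $\{f^j\}_{j\in\Z}$ is equicontinuous at $y$. Moreover, all sufficiently high iterates of a small ball around $y$ are close to $Z$, and $y$ is not periodic. Therefore small closed balls around points of $\Omega_s'$ are admissible. By connectedness, any two points of $\Omega_s'$ are joined by a finite chain of such balls.

It remains to join $\Omega_s'$ to $Z$. In $T_s$ take the segment
$$I_s=\{(0,\tau x_0,0):0\leq\tau\leq1\},\qquad x_0\neq0 \text{ small}.$$
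The coordinate $x$ is constant along orbits in $T_s$, and the orbits of $I_s$ never leave $T_s$. Since no point of $I_s$ is $f$-periodic, the iterates of $I_s$ are pairwise disjoint. The points with $\tau>0$ lie in $\Omega_s'$. The point with $\tau=0$ lies on $\gamma_s$, so it has boxes \eqref{eq:box} for both time directions and is also a point of equicontinuity. Thus $I_s$ is an admissible cell that meets $\Omega_s'$ and $Z$. This proves $\mathbf{A_3}$ and Theorem~\ref{thm:model}.
\end{proof}

\section{The Denjoy--Rees technique}\label{sec:DR}

From now on we use only that $M$ is non-compact and that $f$ and $Z$ satisfy $\mathbf{A_{1,2,3}}$. Call an open set a \emph{bin} if it meets every circle of $Z$. By $\mathbf{A_2}$, \emph{every $f$-orbit meets every bin}.

For $h\in\Diff_c(M)$ put $[h]=hfh^{-1}f^{-1}$, so that $hfh^{-1}=[h]\circ f$. We have
\begin{equation}\label{eq:cocycle}
[hh']=h\,[h']\,h^{-1}\circ[h].
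\end{equation}
We say that $h$ is \emph{$(G,\eps)$-commuting} if $[h]$ has support in $G$ and moves every point by less than $\eps$. The map $h$ itself need not be close to the identity.

\begin{lem}\label{lem:tower}
Let $D$ be an admissible cell, $W$ an open set that meets $D$, $G$ a bin, and $\eps>0$. There is an integer $T$ with the following property. For every open set $U\supset\bigcup_{|j|\leq T}f^j(D)$ there is a $(G,\eps)$-commuting $h\in\Diff_c(U)$ with $h(D)\subset W$.
\end{lem}

\begin{proof}
By compactness of $Z$, after decreasing $\eps$ we may assume that every circle contains a point whose $2\eps$-ball lies in $G$. Choose $\delta>0$ so that all iterates of a compact subset of $D$ of diameter less than $\delta$ have diameter less than $\eps$. Both limit sets of each point of $D$ contain a circle. So such a subset is mapped into $G$ by infinitely many positive and infinitely many negative iterates of $f$.

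Let $E_1,\dots,E_m\subset D$ be given by Lemma~\ref{lem:shrink} for $D$, $W$ and $\delta$. Choose integers
$$-T<\alpha_1<\dots<\alpha_m<0<\beta_m<\dots<\beta_1<T$$
such that $f^{\alpha_i}(E_i)$ and $f^{\beta_i}(E_i)$ lie in $G$.

Given $U$, take an open neighbourhood $B$ of $D$ whose iterates $f^j(B)$, $|j|\leq T$, are pairwise disjoint and lie in $U$. Take open neighbourhoods $B_i\subset B$ of the $E_i$ such that $f^{\alpha_i}(B_i)$ and $f^{\beta_i}(B_i)$ lie in $G$ and have diameter less than $\eps$. Lemma~\ref{lem:shrink} gives $u_i\in\Diff_c(B_i)$ with $u_m\cdots u_1(D)\subset W$.

Let $\nu(j)$ be the number of indices $i$ with $\alpha_i\leq j<\beta_i$. Put $v_j=u_{\nu(j)}\cdots u_1$, with $v_j=\id$ if $\nu(j)=0$. Define
$$h=f^jv_jf^{-j}\quad\text{on }f^j(B),\qquad |j|\leq T,$$
and $h=\id$ elsewhere. Then $h\in\Diff_c(U)$ and $h(D)=v_0(D)\subset W$.

On $f^j(B)$, for $-T<j\leq T$, we have $[h]=f^jv_jv_{j-1}^{-1}f^{-j}$. Elsewhere $[h]=\id$, because $v_{\pm T}=\id$. Now $v_jv_{j-1}^{-1}$ equals $u_i$ if $j=\alpha_i$, equals $u_i^{-1}$ if $j=\beta_i$, and is the identity otherwise. So $[h]$ is supported in the disjoint sets $f^{\alpha_i}(B_i)$ and $f^{\beta_i}(B_i)$, and it preserves each of them.
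\end{proof}

The next lemma turns an arbitrary open set into a bin.

\begin{lem}\label{lem:bins}
Let $G$ be a bin, $V$ a nonempty open set, and $\eps>0$. There is a $(G,\eps)$-commuting $h\in\Diff_c(M)$ such that $h^{-1}(V)$ and $h^{-1}(G)$ are bins.
\end{lem}

\begin{proof}
We first observe that Lemma~\ref{lem:tower} can be applied without losing earlier gains. Suppose that an open set $O$ meets every circle in a compact union of circles $P$. The compact set $\bigcup_{|j|\leq T}f^j(D)$ meets each circle in finitely many points. By compactness of $P$, there are finitely many closed balls in $O$, disjoint from this set, that together meet every circle of $P$. If $U$ misses these balls and $h\in\Diff_c(U)$, then $h^{-1}(O)$ still meets every circle of $P$.

We construct $h$ as a product of finitely many maps from Lemma~\ref{lem:tower}. Suppose that $H$ is the product obtained so far and that $H^{-1}(G)$ is a bin. Given an admissible cell $D$ that meets $H^{-1}(V)$, apply Lemma~\ref{lem:tower} to $D$, to $W=H^{-1}(V)$ and to the bin $H^{-1}(G)$. If $h'$ is the resulting map, replace $H$ by $Hh'$. After this step $H^{-1}(V)\supset D$. By the observation, we can ensure that $H^{-1}(G)$ is still a bin.

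Start with $H=\id$ and perform the step for the cells $D_1,\dots,D_l$ of $\mathbf{A_3}$ in turn. Then $H^{-1}(V)$ meets $Z$.

Next let $D_1',\dots,D_r'$ be the cells of $\mathbf{A_1}$, and let $P_i$ be the union of the circles through $D_i'$. Since $Z$ is connected, we can number the cells so that $P_1$ meets $H^{-1}(V)$ and each later $P_i$ meets $P_1\cup\dots\cup P_{i-1}$. Suppose that $H^{-1}(V)$ meets all circles of $P_1\cup\dots\cup P_{i-1}$. Then it meets $P_i$, hence it meets the admissible cell $\varphi^t(D_i')$ for some $t$. Perform the step for this cell, using the observation also for $O=H^{-1}(V)$ and $P=P_1\cup\dots\cup P_{i-1}$. Afterwards $H^{-1}(V)$ meets all circles of $P_1\cup\dots\cup P_i$.

After $l+r$ steps $H^{-1}(V)$ is a bin. By \eqref{eq:cocycle}, $[H]$ has support in $G$. At each step the map $H$ is uniformly continuous and is known before $h'$ is chosen. So we can make $H[h']H^{-1}$ move points by less than $\eps/(l+r)$, and the final product is $(G,\eps)$-commuting.
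\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $Q_1\subset Q_2\subset\cdots$ be compact sets whose interiors cover $M$. Let $V_1,V_2,\dots$ list the nonempty members of a countable basis, each infinitely often.

\begin{lem}\label{lem:main}
There are maps $\psi_j\in\Diff_c(M)$ and compact sets $K_j\supset K_{j-1}\cup Q_j$, with $\psi_0=\id$ and $K_0=\emptyset$, such that the maps $g_j=\psi_jf\psi_j^{-1}$ satisfy the following conditions for $j\geq1$.
\begin{itemize}
\item[$\mathbf{B_1}$.] $\psi_j^{-1}(M\setminus K_j)$ is a bin.
\item[$\mathbf{B_2}$.] $g_j^{-1}=g_{j-1}^{-1}$ on $K_{j-1}$.
\item[$\mathbf{B_3}$.] $g_j(Q_j)\subset K_j$, and each point of $Q_j$ lies on a finite segment of a $g_j$-orbit that is contained in $K_j$ and meets $V_j$.
\end{itemize}
\end{lem}

\begin{proof}
Condition $\mathbf{B_1}$ also holds for $j=0$. Suppose that step $j-1$ is done. Apply Lemma~\ref{lem:bins} to the bin $\psi_{j-1}^{-1}(M\setminus K_{j-1})$ and the open set $\psi_{j-1}^{-1}(V_j)$. With the resulting map $h$, put $\psi=\psi_{j-1}h$ and $g=\psi f\psi^{-1}$. Then
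$$g=\psi_{j-1}[h]\psi_{j-1}^{-1}\circ g_{j-1},$$
and the first factor is the identity on $K_{j-1}$. Hence $g^{-1}=g_{j-1}^{-1}$ on $K_{j-1}$.

Since $\psi^{-1}(V_j)$ is a bin, every $g$-orbit meets $V_j$. Choose $T\geq1$ with $Q_j\subset\bigcup_{|i|\leq T}g^i(V_j)$. Let $K_j$ be a compact set whose interior contains $K_{j-1}$ and $\bigcup_{|i|\leq T}g^i(Q_j)$. Then $g$ satisfies $\mathbf{B_3}$. By compactness, so does $e\circ g$ for every homeomorphism $e$ that is uniformly close enough to the identity.

It remains to restore $\mathbf{B_1}$. The set $M\setminus K_j$ is nonempty because $M$ is not compact. Apply Lemma~\ref{lem:bins} again, now to the bin $\psi^{-1}(M\setminus K_{j-1})$ and the open set $\psi^{-1}(M\setminus K_j)$. Call the resulting map $h'$ and put $\psi_j=\psi h'$. Then $\mathbf{B_1}$ holds. We have $g_j=e\circ g$, where $e=\psi[h']\psi^{-1}$ is the identity on $K_{j-1}$, so $\mathbf{B_2}$ holds. If $\eps$ is small enough in this second application, $\mathbf{B_3}$ holds as well.
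\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $f$ from Theorem~\ref{thm:model} and the maps $g_j$ from Lemma~\ref{lem:main}. For $k\geq j$ we have $g_k^{-1}=g_j^{-1}$ on $K_j$. Since $g_j(Q_j)\subset K_j$, we also have $g_k=g_j$ on $Q_j$. So the sequences $(g_j)$ and $(g_j^{-1})$ are eventually constant on every compact set. Their limits are smooth and inverse to each other.

Let $g_\infty=\lim g_j$. A segment of a $g_j$-orbit that lies in $K_j$ is also a segment of a $g_\infty$-orbit. By $\mathbf{B_3}$, the $g_\infty$-orbit of every point of $Q_j$ meets $V_j$. Each basic open set occurs as $V_j$ for arbitrarily large $j$, so every orbit of $g_\infty$ is dense.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The complement of $P$ is a tame open manifold whose ends correspond to the points of $P$. Each $g_j$ belongs to a flow, so it fixes every end. For large $j$ the map $g_\infty$ agrees with $g_j$ near a compact domain that separates the ends from one another. Hence $g_\infty$ fixes every end too, and it extends by the identity on $P$.
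\end{proof}

\section{Proof of Theorem~\ref{thm:wild}}\label{sec:wild}

The hypothesis says that the point at infinity is an isolated invariant set. The function $\tau$ below plays the role of the exit time from an isolating block \cite{CE}.

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Let $M_f$ be the mapping torus of $f$, with its suspension flow $\varphi$ and its infinite cyclic cover $\pi\colon M\times\R\to M_f$. Choose a continuous function $b\colon M_f\to[0,1]$ with compact support $K$, equal to $1$ on an open set that meets every $\varphi$-orbit. By compactness there is $T$ such that every point of $K$ reaches $\{b=1\}$ at some time in $[-T,T]$. Define
$$\tau(x)=-\log\ \max_{t\in\R}\ e^{-|t|}\,b(\varphi^t(x)).$$
The maximum is positive, and it is a uniform limit of maxima over compact time intervals. So $\tau$ is finite and continuous. If the maximum is attained at $t_0$, then $\varphi^{t_0}(x)\in K$, and therefore
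$$|t_0|\leq\tau(x)\leq|t_0|+T.$$
Let $O$ be a relatively compact open neighbourhood of $\varphi^{[-T,T]}(K)$. By the last inequality, the open sets
$$U_\pm=\{x:\varphi^{\pm\tau(x)}(x)\in O\}$$
cover $M_f$. The flow deforms each of them into $O$.

The manifold $M_f$ has the homotopy type of a CW complex \cite{MilnorCW}. So the inclusion of $O$ factors, up to homotopy, through a finite complex. The ring $\Lambda=\Z[t,t^{-1}]$ is Noetherian, so the homology of a $\Z$-cover of a finite complex is finitely generated over $\Lambda$. Hence the image of $H_1(\pi^{-1}O)$ in $H_1(M\times\R)=H_1(M)$ is a finitely generated $\Lambda$-module, with $t$ acting by $f_*$. Consider the Mayer--Vietoris sequence
$$H_1(\pi^{-1}U_+)\oplus H_1(\pi^{-1}U_-)\longrightarrow H_1(M)\longrightarrow H_0\big(\pi^{-1}(U_+\cap U_-)\big).$$
The image $I$ of the first map is a submodule of the module just described, so it is finitely generated. The quotient $H_1(M)/I$ embeds in a free abelian group, so it is free abelian. This proves the first assertion.

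For the second, let $\Sigma\subset S^3$ be a solenoid defined by nested solid tori, the $k$th of which winds $k$ times around its predecessor. Then $\check H^1(\Sigma;\Z)\cong\Q$. The manifold $M=(S^3\setminus\Sigma)\times\R^{n-3}$ is a connected open subset of $\R^n$, and $H_1(M;\Z)\cong\Q$ by Alexander duality.

Suppose that $f$ is a minimal homeomorphism of $M$. Then any closed ball meets every orbit. Since $\Q$ has no nonzero free quotient, it must be finitely generated over $\Z[f_*,f_*^{-1}]$. But $f_*$ is multiplication by a nonzero rational number. So the denominators in a finitely generated submodule involve only finitely many primes, a contradiction.
\end{proof}

\appendix
\section{Shrinking a cell by small moves}\label{sec:app}

The order of the quantifiers matters in the following lemma: the sets $E_i$ are fixed before their neighbourhoods are chosen.

\begin{lem}\label{lem:shrink}
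Let $D$ be a cell, $W$ an open set that meets $D$, and $\delta>0$. There are nonempty compact sets $E_1,\dots,E_m\subset D$ of diameter less than $\delta$ with the following property. For any open neighbourhoods $B_i$ of the $E_i$ there are $u_i\in\Diff_c(B_i)$ such that $u_m\cdots u_1(D)\subset W$.
\end{lem}

\begin{proof}
Work in a chart in which $D$ is convex and $0\in D\cap W$. Cover $D$ by the relative interiors of nonempty compact subsets $E_1,\dots,E_l$ of diameter less than $\delta$. By the Lebesgue number lemma there is $\mu\in(0,1)$ such that each segment $[\mu x,x]$, $x\in D$, lies in one of them. Choose $q\geq1$ with $\mu^qD\subset W$, and let $E_1,\dots,E_m$ be this list repeated $q$ times.

Given $B_i$, take a smooth function $\kappa_i\geq0$, equal to $1$ on $E_i$, with compact support in $B_i$ and in the chart. Let $u_i$ be the time $\log(1/\mu)$ map of the field $-\kappa_i(x)x$. Each $u_i$ moves points towards $0$ along rays, so it maps $D$ into itself.

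Follow a point $x\in D$ through one repetition of the list. When the turn of a set containing $[\mu x,x]$ comes, the point lies in $[0,x]$. After that move it lies in $[0,\mu x]$, and it stays there. After $q$ repetitions, $D$ has therefore been mapped into $\mu^qD\subset W$.
\end{proof}

\end{document}
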